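\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{maintheorem}{Theorem}
\newtheorem{maincoro}[maintheorem]{Corollary}
\newtheorem{mainprop}[maintheorem]{Proposition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\cov}{Cov}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\trel}{t_{\mathrm{rel}}}

\begin{document}
\title{Total variation cutoff and the cycles of the underlying graph}
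\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ding, Lubetzky and Peres proved that lazy birth-and-death chains have total-variation cutoff exactly when the relaxation-time is negligible compared to the mixing-time, with a window of at most $\sqrt{\trel\tmix}$. Basu, Hermon and Peres extended this from paths to trees.

We find all classes of graphs on which this criterion holds for every choice of weights. Let $\Lambda$ be the largest $k$ for which the graph contains a path on $k$ vertices and a disjoint cycle of length at least $k$. Every reversible chain has a window of order at most $\sqrt{\Lambda\trel\tmix}$, and on every graph some chain attains this order. Consequently, the criterion holds on a class of graphs if and only if $\Lambda$ is bounded on it.

In addition, once $\Lambda$ is replaced by the length of the longest cycle, the bound holds from every starting point and without reversibility.
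\end{abstract}

\maketitle

\section{Introduction}

A family of finite Markov chains has a \emph{cutoff} if its distance from equilibrium falls from almost $1$ to almost $0$ in a time much shorter than the time it takes to mix. We study which graphs force this behavior as soon as the spectral-gap permits it.

Let $(X_t)$ be an irreducible chain on a finite set $\Omega$, $|\Omega|\ge2$, with kernel $P$ and stationary distribution $\pi$. Write
$$d(t;x):=\max_{A\subset\Omega}|\P_x(X_t\in A)-\pi(A)|~,\qquad \tmix(\epsilon;x):=\min\{t: d(t;x)\le\epsilon\}~.$$
The maxima of these over $x$ are denoted by $d(t)$ and $\tmix(\epsilon)$, and $\tmix:=\tmix(\frac14)$. A sequence of chains exhibits cutoff if $\tmix(\epsilon)/\tmix(1-\epsilon)\to1$ for all $0<\epsilon<1$. It has \emph{window} $w=o(\tmix)$ if $\tmix(\epsilon)-\tmix(1-\epsilon)=O(w)$ for each fixed $\epsilon<\frac12$.

Let $\lambda$ be the norm of $P$ on the mean-zero functions in $L^2(\pi)$, and let $\trel:=1/(1-\lambda)$. For reversible chains $\lambda$ is the largest modulus of a nontrivial eigenvalue, so $\trel$ is the usual relaxation-time. We assume throughout that $\lambda<1$. This is automatic for aperiodic reversible chains, and for \emph{$\alpha$-lazy} chains, those with $P(x,x)\ge\alpha>0$ for all $x$. \emph{Lazy} means $\frac12$-lazy.

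The \emph{graph} of the chain joins $x\ne y$ when $P(x,y)+P(y,x)>0$. For a graph $G$, define
\begin{align*}
L(G)&:=\text{the length of a longest cycle in $G$}~,\\
\Lambda(G)&:=\max\{k: G\text{ has a path on $k$ vertices and a}\\
&\hspace{2.4cm}\text{vertex-disjoint cycle of length at least $k$}\}~.
\end{align*}
Each is set to $2$ if it would otherwise be undefined or smaller than $2$. Thus $2\le\Lambda\le L$, and $\Lambda=2$ for paths, trees and cycles. Our main result bounds the window of an arbitrary reversible chain in terms of $\Lambda$.

\begin{maintheorem}\label{thm-1}
Every irreducible aperiodic reversible chain satisfies, for all $0<\epsilon\le\frac12$,
\begin{equation}\label{eq-main}
\sqrt{\tmix(\epsilon)}-\sqrt{\tmix(1-\epsilon)}\le 41\sqrt{\Lambda\,\trel\log(1/\epsilon)}~.
\end{equation}
In particular,
\begin{equation}\label{eq-window}
\tmix(\epsilon)-\tmix(1-\epsilon)\le 140\log(1/\epsilon)\sqrt{\Lambda\,\trel\,\tmix}~.
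\end{equation}
\end{maintheorem}

For birth-and-death chains, \eqref{eq-window} is the main theorem of \cite{DLP}, with a better dependence on $\epsilon$. We will see that the dependence on $\Lambda$ is optimal on \emph{every} graph, and that \eqref{eq-main} is optimal in $\Lambda$ and $\epsilon$ jointly.

\subsection{Background}
The first cutoffs were found in card shuffling \cite{DiSh,AlDi}, and Diaconis \cite{Diaconis} asked for a way to recognize the phenomenon in general. For reversible chains with $\tmix\to\infty$, the standard bound $\tmix(\epsilon)\ge(\trel-1)\log(1/2\epsilon)$ shows that cutoff requires the \emph{product condition}
\begin{equation}\label{eq-product}
\trel=o(\tmix)~.
\end{equation}
Peres proposed in 2004 that \eqref{eq-product} is also sufficient in many natural classes. Examples of Aldous and of Pak show that it is not sufficient in general; see \cite[Chapter 18]{LPW}.

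For birth-and-death chains, sufficiency was proved in separation by Diaconis and Saloff-Coste \cite{DiSa}, and in total-variation by Ding, Lubetzky and Peres \cite{DLP}; see also \cite{ChSa}. The work closest to ours is that of Basu, Hermon and Peres \cite{BHP}. They characterized cutoff in reversible chains through hitting times of large sets, and deduced that lazy chains on trees satisfy
$$\tmix(\epsilon)-\tmix(1-\epsilon)\le35\sqrt{\trel\tmix/\epsilon}\qquad(\epsilon\le\tfrac14)~.$$
Under \eqref{eq-product} they improved the dependence on $\epsilon$ to $\sqrt{\log(1/\epsilon)}$. They also treated chains on $\{1,\ldots,n\}$ with bounded jumps and with $P(i,i\pm1)$ bounded away from $0$; that result restricts the weights, and is not contained in ours. Hermon \cite{Hermon} extended the hitting-time characterization to given initial distributions, and to non-reversible chains at the cost of a factor $\log\trel$.

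Condition \eqref{eq-product} is also known to suffice in several classes of a different nature, such as exclusion with reservoirs \cite{Salez} and sparse walks on abelian groups \cite{BHS}. Pedrotti and Salez \cite{PS} recently bounded the window of any continuous-time chain by the inverse of a non-equilibrium Poincar\'e constant. Here we keep the ordinary relaxation-time, allow arbitrary weights, and ask what must be assumed about the graph.

\subsection{Total-variation cutoff}
The answer is that the shape of Aldous's example, a long path leading into a long cycle, is the only obstruction.

\begin{maincoro}\label{cor-classes}
For a class $\mathcal G$ of finite connected graphs, the following are equivalent.
\begin{enumerate}[(i)]
\item $\Lambda$ is bounded on $\mathcal G$.
\item Every sequence of lazy reversible chains with graphs in $\mathcal G$ that satisfies \eqref{eq-product} exhibits cutoff.
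\end{enumerate}
In that case the window is at most $\sqrt{\trel\tmix}$, and aperiodicity may replace laziness.
\end{maincoro}

Besides trees, this covers all graphs whose $2$-connected blocks have bounded size, the graphs $K_{2,n}$, and cycles of any length with trees of bounded depth attached. The implication (ii)$\Rightarrow$(i) comes from the first part of the next result.

\begin{mainprop}\label{prop-tight}
There is an absolute constant $c>0$ for which the following hold.
\begin{enumerate}[(a)]
\item Every connected graph with at least two vertices is the graph of a lazy reversible chain with $\tmix\le5\Lambda\trel$ and
$\sqrt{\tmix(\frac14)}-\sqrt{\tmix(\frac34)}\ge c\sqrt{\Lambda\trel}$.
\item Every such graph is the graph of a lazy reversible chain with
$\sqrt{\tmix(\frac14;x)}-\sqrt{\tmix(\frac34;x)}\ge c\sqrt{L\trel}$ for some state $x$.
\item For every $k\ge2$ there is a sequence of lazy reversible chains with $\Lambda=L=k$, satisfying \eqref{eq-product}, such that for all $0<\epsilon<\frac12$
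$$\Big(\sqrt{\tmix(\epsilon)}-\sqrt{\tmix(1-\epsilon)}\Big)\Big/\sqrt{\trel}\;\to\; z_\epsilon\sqrt{k/2}~,$$
where $z_\epsilon$ is the $(1-\epsilon)$-quantile of the standard normal distribution.
\end{enumerate}
\end{mainprop}

Since $z_\epsilon\sim\sqrt{2\log(1/\epsilon)}$ as $\epsilon\to0$, the constant $41$ in \eqref{eq-main} cannot be lowered below $1$. Part (b) shows that $\Lambda$ does not control the window from a prescribed starting point. There the correct parameter is $L$, and reversibility is not needed.

\begin{maintheorem}\label{thm-all}
Every irreducible chain with $\lambda<1$, reversible or not, satisfies
$$\sqrt{\tmix(\epsilon;x)}-\sqrt{\tmix(1-\epsilon;x)}\le12\sqrt{L\,\trel\log(1/\epsilon)}$$
for every state $x$ and all $0<\epsilon\le\frac12$.
\end{maintheorem}

Theorems \ref{thm-1} and \ref{thm-all} also hold in continuous time, where $\trel$ is the inverse spectral-gap of the symmetrized generator. Without reversibility, cutoff need not imply \eqref{eq-product}, but it does when all cycles are short.

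\begin{maincoro}\label{cor-nonrev}
Consider a sequence of irreducible chains, not necessarily reversible, with $L$ bounded. Suppose that they run in continuous time, or that they are $\alpha$-lazy for a fixed $\alpha>0$ and $\tmix\to\infty$. Then cutoff occurs if and only if $\trel=o(\tmix)$.
\end{maincoro}

The proofs for paths and trees split a hitting time into independent passage times between cut vertices, which a general graph does not have. We split it at the last exits from a growing connected set instead. Wilson's algorithm shows that the resulting pieces are weakly correlated, and a positivity argument in the complex plane bounds their second moments.

Section \ref{sec:rev} contains the proofs of Corollary \ref{cor-classes}, Theorem \ref{thm-1} and Proposition \ref{prop-tight}. Section \ref{sec:nonrev} treats non-reversible and continuous-time chains, and Section \ref{sec:conclusion} lists some open problems.

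\section{Cutoff in reversible chains}\label{sec:rev}
A set of states is \emph{connected} if it induces a connected subgraph. We write $\tau_K:=\min\{t\ge0:X_t\in K\}$, and $P_U$ for the principal submatrix of $P$ indexed by $U$. Norms and inner products are those of $L^2(\pi)$. For real $f$, let
$$\cE(f):=\langle(I-P)f,f\rangle=\tfrac12\sum_{x,y}\pi(x)P(x,y)(f(x)-f(y))^2~.$$
With or without reversibility, $\cE(f)\ge\var_\pi(f)/\trel$. As in \cite[Section 2.2]{DLP}, the Cauchy--Schwarz inequality then gives
\begin{equation}\label{eq-dirichlet}
\cE(f)\ge(1-\pi(S))\|f\|^2/\trel\qquad\text{if $f$ vanishes outside $S$}~.
\end{equation}
Applied to a Perron eigenvector of $P_{\Omega\setminus K}$, this shows that its spectral radius $\rho_K$ satisfies
\begin{equation}\label{eq-kappa}
1/(1-\rho_K)\le\trel/\pi(K)~.
\end{equation}

\subsection{Proof of Corollary \ref{cor-classes}}
If $\Lambda$ is bounded and \eqref{eq-product} holds, then the right side of \eqref{eq-window} is $O(\sqrt{\trel\tmix})=o(\tmix)$ for fixed $\epsilon$. This gives cutoff with the stated window. If $\Lambda$ is unbounded, choose graphs in $\mathcal G$ with $\Lambda\to\infty$, and take the chains of Proposition \ref{prop-tight}(a). They have $\tmix\ge c^2\Lambda\trel$, so \eqref{eq-product} holds. However, $\sqrt{\tmix(\frac34)/\tmix(\frac14)}\le1-c/\sqrt5$, so there is no cutoff. \qed

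\subsection{Proof of Theorem \ref{thm-1}}
The theorem follows from two propositions, neither of which assumes reversibility. The first relies on the following estimate, for some integer $M\ge2$:
\begin{equation}\label{eq-M}
\|P^s(I-P^M)f\|\le\tfrac52M^2\lambda^s(1-\lambda)\|f\|\qquad\text{whenever }s\ge\trel,\ \E_\pi f=0~.
\end{equation}
For $s\ge\trel$ the function $r^s(1-r)$ increases on $[0,\lambda]$. Hence, by the spectral theorem, reversible chains satisfy \eqref{eq-M} with $M=2$.

\begin{proposition}\label{prop-good}
Suppose that \eqref{eq-M} holds with $M\le3^\ell$, where $\ell\ge2$, and let $0<\delta\le\frac14$. There is an integer $t_0\ge0$ with $t_0+1\le4\ell\,\trel\log(1/\delta)$ and the following property. For every $A\subset\Omega$ there is a connected set $K$ with $\pi(K)>1-\delta$ such that
$$|P^s(y,A)-\pi(A)|\le\delta\qquad\text{for all $y\in K$ and all $s\ge t_0$}~.$$
\end{proposition}

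Sets of this kind were introduced in \cite{BHP}, using Starr's maximal inequality. What we add is that $K$ can be taken connected, which the second proposition needs.

\begin{proposition}\label{prop-worst}
Let $K$ be a nonempty connected set, $\kappa=1/(1-\rho_K)$ and $0<\delta\le\frac14$. If $\P_x(\tau_K>t)>\delta$ for some $x$ and $t\ge0$, then there is a state $y$ such that
$$\P_y\Big(\sqrt{\tau_K}\ge\sqrt t-23\sqrt{\Lambda\kappa\log(1/\delta)}\Big)\ge1-\delta~.$$
\end{proposition}

\begin{proof}[\textbf{\emph{Proof of Theorem \ref{thm-1}}}]
Put $\delta=\epsilon/2$, so that $\log(1/\delta)\le2\log(1/\epsilon)$, and take $t_0$ from Proposition \ref{prop-good} with $\ell=2$. Then $t_0+1\le8\Lambda\trel\log(1/\epsilon)$, so we may assume that $t:=\tmix(\epsilon)-t_0-1\ge0$.

Choose $x$ and $A$ with $|P^{t+t_0}(x,A)-\pi(A)|>\epsilon$, and let $K$ be the connected set associated with $A$. The strong Markov property at $\tau_K$ gives
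\begin{equation}\label{eq-upper}
\epsilon<|P^{t+t_0}(x,A)-\pi(A)|\le\delta+\P_x(\tau_K>t)~,
\end{equation}
so $\P_x(\tau_K>t)>\delta$. In the other direction, $d(s;y)>1-\delta-\P_y(\tau_K\le s)$ for all $s$ and $y$. Hence
\begin{equation}\label{eq-lower}
\P_y(\sqrt{\tau_K}\ge r)\ge1-\delta\quad\Longrightarrow\quad\sqrt{\tmix(1-\epsilon;y)}\ge r~.
\end{equation}
By \eqref{eq-kappa} we have $\kappa\le\frac43\trel$. Proposition \ref{prop-worst} and \eqref{eq-lower} therefore yield
$$\sqrt{\tmix(1-\epsilon)}\ge\sqrt t-23\sqrt{\tfrac83\Lambda\trel\log(1/\epsilon)}~.$$
Since $\sqrt{\tmix(\epsilon)}\le\sqrt t+\sqrt{t_0+1}$ and $23\sqrt{8/3}+\sqrt8<41$, this proves \eqref{eq-main}. To obtain \eqref{eq-window}, use $a-b\le2\sqrt a(\sqrt a-\sqrt b)$ and the standard bound $\tmix(\epsilon)\le\lceil\log_2(1/\epsilon)\rceil\tmix\le2\log_2(1/\epsilon)\tmix$.
\end{proof}

\subsection{Proof of Proposition \ref{prop-good}}
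Let $t_0=\lceil\trel\log(3M^2\delta^{-3/2})\rceil$. As $\ell\ge2$ and $\delta\le\frac14$, we have $\log(3M^2)\le2\ell\log(1/\delta)$, and the stated bound on $t_0+1$ follows. Set
$$f=\one_A-\pi(A)~,\qquad e_s=|P^s(I-P^M)f|~,\qquad h=\sum_{s\ge t_0}e_s~.$$
Since $P^sf\to0$, telescoping gives $|P^sf|\le\sum_{j\ge0}e_{s+jM}\le h$ for all $s\ge t_0$. It thus suffices to find a connected component of $\{h<\delta\}$ of measure greater than $1-\delta$.

We have $\|f\|\le\frac12$ and $3M^2\lambda^{t_0}\le\delta^{3/2}$, so \eqref{eq-M} implies
$$\|h\|<\tfrac12\delta^{3/2}~,\qquad\|e_{t_0}\|<\tfrac12\delta^{3/2}/\trel~.$$
Moreover $Pe_s\ge e_{s+1}$, whence $h-Ph\le e_{t_0}$. As $h\ge0$, it follows that
$$\cE(h)\le\langle e_{t_0},h\rangle<\delta^3/(4\trel)~.$$

Let $g=\max\{1-h/\delta,0\}$. Then $\cE(g)\le\cE(h)/\delta^2<\delta/(4\trel)$, and $\|g\|\ge1-\|h\|/\delta\ge\frac12$. Let $K_i$ be the components of $\{h<\delta\}$, and let $K$ be one of largest measure. No edge joins two components, so $\cE(g)=\sum_i\cE(g\one_{K_i})$. Applying \eqref{eq-dirichlet} to each term gives
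$$\tfrac14(1-\pi(K))\le(1-\pi(K))\|g\|^2\le\trel\,\cE(g)<\delta/4~.\qed$$

\subsection{Concentration of hitting times}\label{sec:hit}
In this subsection the chain need not be irreducible. The setting is as follows.
\begin{enumerate}[(H)]
\item The vertex set of a finite graph $G$ is split into a nonempty connected set $K$ and its complement $D$. At each step the chain stays in place or crosses an edge of $G$. The spectral radius of $P_D$ is at most $\rho<1$. No cycle of $G$ is longer than $L$, where $L\ge2$.
\end{enumerate}
We write $\tau=\tau_K$ and $\kappa=1/(1-\rho)$.

\begin{theorem}\label{thm-hit}
Assume \textup{(H)}, fix $x$, and let $\mu=\E_x\tau$. Then
\begin{equation}\label{eq-var}
\var_x\tau\le6L\kappa\mu~.
\end{equation}
Furthermore, for every $u>0$, each of the events $\sqrt\tau\ge\sqrt\mu+\sqrt{7L\kappa u}$ and $\sqrt\tau\le\sqrt\mu-\sqrt{7L\kappa u}$ has $\P_x$-probability at most $e^{-u}$.
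\end{theorem}

We will use the fact that (H) survives conditioning. For $W\subset D$, let $q(y)=\P_y(\tau<\tau_W)$. Conditioned on $\tau<\tau_W$, and up to time $\tau$, the chain has kernel $P(y,y')q(y')/q(y)$ on $\{q>0\}$. It moves in $G-W$. The restriction of this kernel to $D\cap\{q>0\}$ is similar to a principal submatrix of $P_D$, so (H) holds for it with the same $K$ and $\rho$.

Since $e^\theta\le1/(1-\theta)$ for $\theta<1$, we also have
\begin{equation}\label{eq-tilt-kappa}
\frac1{1-\rho e^\theta}\le\frac{\kappa}{1-\kappa\theta}\qquad\text{for }0\le\theta<1/\kappa~.
\end{equation}

We next recall the loop decomposition of a walk; see \cite[Chapter 9]{LL}. For $v\in U\subset D$, let $F_{U,v}(w)=\sum_{n\ge1}f_nw^n$, where $f_n$ is the probability that the chain started at $v$ first returns to $v$ at time $n$ without having left $U$. If $\rho e^{\Re z}<1$, then $|F_{U,v}(e^z)|<1$ by the renewal equation, and we set
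$$\psi_{U,v}(z):=z-\log\big(1-F_{U,v}(e^z)\big)~,$$
with the principal branch. Thus
\begin{equation}\label{eq-psi}
e^{\psi_{U,v}(z)}=\sum_{n\ge0}e^{z(n+1)}P_U^n(v,v)=\frac{\det(e^{-z}I-P_{U\setminus\{v\}})}{\det(e^{-z}I-P_U)}~,
\end{equation}
the last equality being Cramer's rule.

For a walk $\omega=(\omega_0,\ldots,\omega_n)$ in $U$, write $|\omega|=n+1$ and $P(\omega)=\prod_iP(\omega_{i-1},\omega_i)$. Its \emph{loop-erasure} $\gamma=(v_1,\ldots,v_k)$ is defined by
\begin{equation}\label{eq-LE}
s_0=0~,\qquad v_i=\omega_{s_{i-1}}~,\qquad s_i=1+\max\{t:\omega_t=v_i\}~,
\end{equation}
continued until $s_k=|\omega|$. The walks with loop-erasure $\gamma$ are obtained by choosing, for each $i$, an arbitrary closed walk at $v_i$ in $U_i=U\setminus\{v_1,\ldots,v_{i-1}\}$; this closed walk occupies $s_i-s_{i-1}$ time units. Summing over these walks,
\begin{equation}\label{eq-loop}
\sum_{\omega}P(\omega)e^{z|\omega|}=P(\gamma)\,\Phi_{U,\gamma}(z)~,\qquad\Phi_{U,\gamma}(z):=\exp\Big(\sum_{i=1}^k\psi_{U_i,v_i}(z)\Big)~.
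\end{equation}
We use this formula to define $\Phi_{U,\gamma}$ for any sequence $\gamma$ of distinct vertices of $U$. The determinants in \eqref{eq-psi} telescope, so $\Phi_{U,\gamma}$ depends only on the \emph{set} of vertices of $\gamma$.

\begin{lemma}\label{lem-loops}
Let $v\in U\subset D$, $\psi=\psi_{U,v}$ and $r=1/(L\kappa)$.
\begin{enumerate}[(a)]
\item If $\rho e^{\Re z}<1$, then $|\psi'(z)|\le1/(1-\rho e^{\Re z})$. In particular, $0\le\psi'(0)\le\kappa$, and $|\psi'(z)|\le2\kappa$ when $\Re z\le1/(2\kappa)$.
\item If $|z|\le r$ and $\Im z\ge0$, then $0\le\Im\psi(z)\le2/L$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $F=F_{U,v}$ and $w=e^{\Re z}$. On $[0,1/\rho)$ the function $F$ is convex and less than $1$, so $F'(w)(1-\rho w)\le\rho(1-F(w))$. Its coefficients are nonnegative, and therefore
$$|\psi'(z)|\le1+\frac{wF'(w)}{1-F(w)}\le\frac1{1-\rho w}~.$$
Together with \eqref{eq-tilt-kappa}, this proves (a).

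As $\psi$ is real on the real axis and $r\le1/(2\kappa)$, part (a) gives $|\Im\psi(z)|\le2\kappa r=2/L$. We prove that $\Im\psi(z)\ge0$ by induction on $|U|$. By \eqref{eq-loop},
$$F(e^z)=e^zP(v,v)+\sum_\gamma e^zP(v,v_1)P(\gamma)P(v_k,v)\,\Phi_{U\setminus\{v\},\gamma}(z)~,$$
where $\gamma=(v_1,\ldots,v_k)$ ranges over self-avoiding paths in $U\setminus\{v\}$. In a nonzero term, either $k=1$ or $\gamma$ forms a cycle with $v$, so $k\le L-1$. By the induction hypothesis, every nonzero term has its argument in $[0,r+2(L-1)/L]\subset[0,\pi]$. Hence $\Im F(e^z)\ge0$, and so $\Im\psi(z)\ge0$.
\end{proof}

The next lemma is a substitute for independence. It uses Wilson's theorem \cite{Wilson} in the following form. There is a random spanning forest of $G$, each of whose trees contains exactly one vertex of $K$, such that for every $y\in D$ the forest path from $y$ to $K$ is distributed as the loop-erasure of $(X_0,\ldots,X_\tau)$ under $\P_y$.

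\begin{lemma}\label{lem-means}
Let $W\subset D$ be connected. Let $y,y'\notin W$ each have a neighbor in $W$, and suppose that $\tau<\tau_W$ has positive probability from both. Then
$$\big|\E_y[\tau\mid\tau<\tau_W]-\E_{y'}[\tau\mid\tau<\tau_W]\big|\le L\kappa~.$$
\end{lemma}
\begin{proof}
Assume that $y\ne y'$. We work with the conditioned chain, whose state space we denote by $D'\cup K$. For $S\subset D'$, let $H(S)=(\log\Phi_{D',S})'(0)$. By \eqref{eq-loop}, $H(S)$ is the mean of $\tau$ given that the loop-erasure of $(X_0,\ldots,X_{\tau-1})$ has vertex set $S$. The vertices of $S$ may be listed in any order, so by Lemma \ref{lem-loops}(a), adding a vertex to $S$ increases $H(S)$ by an amount in $[0,\kappa]$. Consequently,
$$|H(S)-H(S')|\le\kappa\,|S\triangle S'|~.$$

Take Wilson's forest for the conditioned chain, and let $S,S'$ be the sets of vertices of $D'$ on the paths from $y,y'$ to $K$. The two expectations in the lemma equal $\E H(S)$ and $\E H(S')$. Adding a spanning tree of $K$ to the forest produces a tree in $G-W$, in which the path from $y$ to $y'$ contains $S\triangle S'$. Since $W$ is connected, this path can be closed through $W$ into a cycle of $G$. Hence $|S\triangle S'|\le L$.
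\end{proof}

\begin{proof}[\textbf{\emph{Proof of Theorem \ref{thm-hit}}}]
We may assume that $x\in D$. List the vertices of the component of $x$ in $D$ as $x_1=x,x_2,\ldots,x_N$, so that each $W_j=\{x_1,\ldots,x_j\}$ is connected, and let $W_0=\emptyset$. Define
$$\sigma_0=0~,\qquad\sigma_j=1+\max\{t<\tau:X_t\in W_j\}~,\qquad\xi_j=\sigma_j-\sigma_{j-1}\ge0~.$$
Then $\tau=\sigma_N=\sum_j\xi_j$, and so
\begin{equation}\label{eq-var-split}
\var_x\tau\le\sum_j\E_x\xi_j^2+2\sum_j\cov_x(\xi_j,\tau-\sigma_j)~.
\end{equation}

Let $\cF_j$ be generated by the finite path $(X_0,\ldots,X_{\sigma_j})$, which determines $\xi_j$. A possible value of this path occurs exactly when the chain begins by following it and then reaches $K$ before $W_j$. Hence, given $\cF_j$, the remainder of the trajectory is the chain started at $X_{\sigma_j}$ and conditioned on $\tau<\tau_{W_j}$. For $j\ge1$, the vertex $X_{\sigma_j}$ has a neighbor in $W_j$. By Lemma \ref{lem-means}, $\E_x[\tau-\sigma_j\mid\cF_j]$ takes its values in a fixed interval of length $L\kappa$. As $\xi_j\ge0$, we obtain
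\begin{equation}\label{eq-cov}
\cov_x(\xi_j,\tau-\sigma_j)\le L\kappa\,\E_x\xi_j~.
\end{equation}

To bound $\E_x\xi_j^2$, condition on $\cF_{j-1}$ and on $\xi_j>0$. Then $\omega=(X_{\sigma_{j-1}},\ldots,X_{\sigma_j-1})$ is a walk in $U=D\setminus W_{j-1}$ from $y=X_{\sigma_{j-1}}$ to $x_j$, with $|\omega|=\xi_j$, and its law is proportional to $P(\omega)$. Its loop-erasure has at most $L-1$ vertices. Indeed, either $y=x_j$, or $j\ge2$ and the loop-erasure can be closed into a cycle through $W_{j-1}$. By \eqref{eq-loop}, $\E_xe^{z\xi_j}$ is thus a convex combination of the constant $1$ and of functions $\Phi_{U,\gamma}(z)/\Phi_{U,\gamma}(0)$ in which $\gamma$ has at most $L-1$ vertices. Lemma \ref{lem-loops}(b) now shows that, with $r=1/(L\kappa)$,
$$\sum_{n\ge1}\frac{\E_x\xi_j^n}{n!}\,r^n\sin n\phi=\Im\,\E_x\exp(re^{i\phi}\xi_j)\ge0\qquad\text{for }0\le\phi\le\pi~.$$
As in Rogosinski's coefficient bound for typically real functions \cite{Rog}, we integrate this over $[0,\pi]$ against $2\sin\phi-\sin2\phi\ge0$. The result is $2r\,\E_x\xi_j\ge\frac12r^2\,\E_x\xi_j^2$, that is,
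$$\E_x\xi_j^2\le4L\kappa\,\E_x\xi_j~.$$
Combining this with \eqref{eq-var-split} and \eqref{eq-cov} proves \eqref{eq-var}.

For the tail bounds, let $a=7L\kappa$, $\theta<1/a$ and $\varphi_\theta(y)=\E_ye^{\theta\tau}$. Tilting the law of the trajectory by $e^{\theta\tau}$ gives the chain with kernel $e^\theta P(y,y')\varphi_\theta(y')/\varphi_\theta(y)$ for $y\in D$. This chain satisfies (H) with $\rho e^\theta$ in place of $\rho$, and $1/(1-\rho e^\theta)\le\frac{14}{13}\kappa$ by \eqref{eq-tilt-kappa}. Under it, $\tau$ has mean $m(\theta)=\frac{d}{d\theta}\log\varphi_\theta(x)$ and variance $m'(\theta)$. So \eqref{eq-var} gives $m'\le am$, which means that $m(\theta)e^{-a\theta}$ is non-increasing. Integrating, we get for either sign of $\theta$
$$\log\E_xe^{\theta\tau}\le\frac\mu a\big(e^{a\theta}-1\big)\le\frac{\mu\theta}{1-a\theta}~.$$
Given $t>0$, the choice $a\theta=1-\sqrt{\mu/t}$ yields $\E_xe^{\theta(\tau-t)}\le\exp(-(\sqrt t-\sqrt\mu)^2/a)$. By Markov's inequality, this bounds $\P_x(\tau\ge t)$ if $t>\mu$, and $\P_x(\tau\le t)$ if $t<\mu$. Since $\tau\ge1$, both tail bounds follow.
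\end{proof}

\subsection{Proof of Proposition \ref{prop-worst}}
The graph may now have long cycles. However, deleting any path on $k:=\Lambda+1$ vertices leaves no cycle longer than $\Lambda$. We show that the first $k$ vertices of the loop-erasure are settled after a short time, and restart the chain at that time.

Write $\tau=\tau_K$ and $D=\Omega\setminus K$; the hypothesis forces $x\in D$. Set
$$u=\log(6/\delta^2)~,\qquad s=\lceil2\kappa(k+u)\rceil~,\qquad w=\sqrt s+\sqrt{7\Lambda\kappa u}~.$$
Apply \eqref{eq-LE} to $(X_0,\ldots,X_{\tau-1})$. Let $\sigma=s_k$ if the loop-erasure has at least $k$ vertices, and $\sigma=\tau$ otherwise. Given the loop-erasure, the increments $s_i-s_{i-1}$ are independent, with moment generating functions $\exp(\psi_{U_i,v_i}(\theta)-\psi_{U_i,v_i}(0))$. Lemma \ref{lem-loops}(a), which does not depend on $L$, gives $\E_xe^{\sigma/(2\kappa)}\le e^k$. Therefore
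\begin{equation}\label{eq-sigma}
\P_x(\sigma>s)\le e^{-u}~.
\end{equation}

Condition on the finite path $(X_0,\ldots,X_\sigma)$, and let $\mu$ be the conditional mean of $\tau-\sigma$. If $\sigma<\tau$, this path determines $W=\{v_1,\ldots,v_k\}$, and the remainder of the trajectory is the chain conditioned on $\tau<\tau_W$. That chain satisfies (H) on a subgraph of $G-W$, with $\Lambda$ in place of $L$. By Theorem \ref{thm-hit},
\begin{equation}\label{eq-after-sigma}
\P_x\big(|\sqrt{\tau-\sigma}-\sqrt\mu|>\sqrt{7\Lambda\kappa u}\big)\le2e^{-u}~.
\end{equation}

On the event $\{\sigma\le s\}$, the times $s_1,s_2,\ldots$ up to $\sigma$ are unchanged if \eqref{eq-LE} is applied to the truncated walk $(X_j)_{j<\min\{s,\tau\}}$. Hence there is a nonnegative function $\hat\mu$ of $(X_0,\ldots,X_s)$ that equals $\mu$ on this event. By \eqref{eq-sigma} and \eqref{eq-after-sigma}, the event
$$B=\{|\sqrt\tau-\sqrt{\hat\mu}|>w\}$$
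has probability at most $3e^{-u}=\delta^2/2$. By Markov's inequality, the event $B'=\{\P_x(B\mid X_0,\ldots,X_s)>\delta\}$ has probability at most $\delta/2$.

Since $\P_x(\tau>t)>\delta$, the event $\{\tau>t\}\setminus(B\cup B')$ has positive probability. Fix a value of $(X_0,\ldots,X_s)$ that occurs on it with positive probability, and let $y$ be its last state. For this value, $\sqrt{\hat\mu}\ge\sqrt t-w$. Conditionally on it, we thus have $\sqrt\tau\ge\sqrt t-2w$ with probability at least $1-\delta$. The Markov property at time $s$ and the bound $\sqrt s\le w$ give
$$\P_y(\sqrt\tau\ge\sqrt t-3w)\ge1-\delta~.$$
Finally, $4.5\le u\le3.3\log(1/\delta)$ and $k\le\frac32\Lambda$. So $s\le2\Lambda\kappa u$, and
$$3w\le3(\sqrt2+\sqrt7)\sqrt{\Lambda\kappa u}\le23\sqrt{\Lambda\kappa\log(1/\delta)}~.\qed$$

\subsection{Tightness of the bound on the cutoff window}
The examples are variants of Aldous's chain. As in \cite[Section 2.3]{DLP}, we obtain them by perturbing an absorbing chain.

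A \emph{routing} of a connected graph consists of a numbering $0,\ldots,n$ of its vertices and, for each $x\ne0$, a distribution $S(x,\cdot)$ on the neighbors of $x$ with smaller numbers. Declare some nonempty set of nonzero vertices to be \emph{slow}. Let $N_x$ be the number of slow vertices on the random route from $x$ to $0$. Let $\Gamma_j$ be a sum of $j$ independent exponential variables of mean $1$, independent of the route, and put
$$\Delta_x(t)=\P(\Gamma_{N_x}>t)~,\qquad\Delta(t)=\max_x\Delta_x(t)~.$$

\begin{lemma}\label{lem-routing}
For any routing and slow set on $G$, there are lazy reversible chains with graph $G$, indexed by $R\to\infty$, such that $\trel\sim R$ and $d(\lfloor tR\rfloor;x)\to\Delta_x(t)$ for all $x$ and $t>0$.
\end{lemma}
\begin{proof}
Let $R\ge4$, and let $q_x=1/R$ if $x$ is slow and $q_x=\frac14$ otherwise. Let $P_0$ be the chain absorbed at $0$ which, from $x\ne0$, moves according to $S(x,\cdot)$ with probability $q_x$ and otherwise stays in place. It is triangular, so its largest nontrivial eigenvalue is $1-1/R$. Started from $x$, it has $\tau_0/R\to\Gamma_{N_x}$ in distribution.

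For each edge $\{x,y\}$ with $y<x$, set $P(x,y)=P_0(x,y)+\eta$ and $P(y,x)=\eta^{x-y}P(x,y)$, and put the remaining mass on the diagonal. For small $\eta>0$ this chain is lazy, has graph $G$, and is reversible with respect to $\pi(x)\propto\eta^x$. As $\eta\to0$, we have $P\to P_0$ and $\pi(0)\to1$. So $\trel\to R$, and for each $j$, $d(j;x)$ tends to the probability that $\tau_0>j$ under $P_0$. It remains to take $\eta$ small enough in terms of $R$.
\end{proof}

\begin{proof}[\textbf{\emph{Proof of Proposition \ref{prop-tight}}}]
Routing along a spanning tree with a single slow vertex $x$ gives $\Delta(t)=\Delta_x(t)=e^{-t}$. This proves (a) and (b) when $\Lambda$, respectively $L$, is below any given absolute constant. We may therefore assume that these parameters are large.

(a) Let $m=\lfloor\Lambda/2\rfloor$, and take a path and a cycle as in the definition of $\Lambda$. Join them by a shortest path, and keep the longer half of the original path. This gives a tail with at least $m$ vertices outside the cycle, attached to the cycle at a vertex $b$. Let $0$ be a neighbor of $b$ on the cycle. Route the tail towards $b$. From $b$, go to $0$ either directly or around the cycle, each with probability $\frac12$. Route all other vertices along shortest paths to this subgraph. Declare slow $m$ vertices of the tail and $m$ interior vertices of the long arc.

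The far end of the tail maximizes $N_x$ stochastically, so
$$\Delta(t)=\tfrac12\P(\Gamma_m>t)+\tfrac12\P(\Gamma_{2m}>t)~.$$
For large $m$, the law of large numbers shows that $\Delta(1.1m)$ and $\Delta(1.9m)$ both lie in $(\frac14,\frac34)$, while $\Delta(3m)<\frac14$. For large $R$, Lemma \ref{lem-routing} then gives $\tmix(\frac34)\le1.1mR$ and $1.9mR\le\tmix\le3mR$, as required.

(b) Use a longest cycle with no tail, and let all $m=L-2$ interior vertices of the long arc be slow. Then $\Delta_b(t)=\frac12\P(\Gamma_m>t)$. So for large $m$ and $R$, we have $\tmix(\frac34;b)\le0.1mR$ and $\tmix(\frac14;b)\ge0.9mR$.

(c) For $k\ge3$, take a tail of $k$ slow vertices followed by $n$ cycles of length $k$, each routed as in (b), with the exit vertex of each cycle serving as the entry vertex of the next. Then $\Lambda=L=k$, and the far end of the tail is the worst starting point. So $\Delta$ is the tail function of $\Gamma_k+Z_1+\cdots+Z_n$, where the summands are independent and each $Z_i$ equals $0$ or $\Gamma_{k-2}$ with equal probability. For $k=2$, take a path with $n$ slow vertices, so that $\Delta$ is the tail function of a sum of $n$ exponential variables $Z_i$. In both cases $\var Z_i/\E Z_i=k/2$, and the central limit theorem gives
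$$\sqrt{\Delta^{-1}(\epsilon)}-\sqrt{\Delta^{-1}(1-\epsilon)}\to z_\epsilon\sqrt{k/2}\qquad(n\to\infty)~.$$
By Lemma \ref{lem-routing} and monotonicity, we can choose $R=R(n)$ so that $\tmix(\epsilon)/\trel$ is within $1$ of $\Delta^{-1}(\epsilon)$ for all $\epsilon\in[\frac1n,1-\frac1n]$. As $\Delta^{-1}(\epsilon)$ has order $n$ for fixed $\epsilon$, the claim follows.
\end{proof}

\section{Non-reversible chains and continuous-time chains}\label{sec:nonrev}
In the proof of Theorem \ref{thm-1}, reversibility served only to verify \eqref{eq-M}. We replace it with the classical cycle decomposition. The consequences of short cycles for the spectrum and for the sector condition are well known; see \cite{KS,KLO}.

The flow $\pi(x)P(x,y)$ is a circulation. It is therefore a sum of constant flows, of weights $w_c>0$, around simple directed cycles $c=(c_0,\ldots,c_{k-1})$ with $1\le k\le L$. Consider the Hilbert space of complex functions of the pairs $(c,i)$, $i\in\mathbb Z/k\mathbb Z$, in which $(c,i)$ has weight $w_c$. Let $Jf(c,i)=f(c_i)$ and $Vg(c,i)=g(c,i+1)$. Then
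\begin{equation}\label{eq-dilation}
P=J^*VJ~,
\end{equation}
where $J$ is an isometry, $V$ is unitary, and every eigenvalue of $V$ is a root of unity of order at most $L$.

\subsection{Proof of Theorem \ref{thm-all}}
Let $M$ be the least common multiple of $1,\ldots,L$. By a theorem of Hanson \cite{Hanson}, $M\le3^L$.

\begin{lemma}\label{lem-M}
With this $M$, every irreducible chain with $\lambda<1$ satisfies \eqref{eq-M}.
\end{lemma}
\begin{proof}
The theorem of Crouzeix and Palencia \cite{CP} states that, for a Hilbert space operator $T$ and a polynomial $p$, the norm of $p(T)$ is at most $1+\sqrt2$ times the supremum of $|p|$ on the numerical range $\{\langle Tf,f\rangle:\|f\|=1\}$. We apply it to the restriction of $P$ to the mean-zero functions.

Let $z$ lie in the numerical range. Then $|z|\le\lambda$, and by \eqref{eq-dilation}, $z=\E\zeta$ for some random $M$-th root of unity $\zeta$. Let $\zeta'$ be an independent copy of $\zeta$. Distinct $M$-th roots of unity are at distance at least $4/M$, so
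$$|1-z^M|=|\E(\zeta^M-z^M)|\le M\,\E|\zeta-\zeta'|\le\frac{M^2}4\,\E|\zeta-\zeta'|^2=\frac{M^2}2(1-|z|^2)\le M^2(1-|z|)~.$$
For $s\ge\trel$, it follows that $|z^s(1-z^M)|\le M^2\lambda^s(1-\lambda)$. Finally, $1+\sqrt2<\frac52$.
\end{proof}

Put $\delta=\epsilon/2$, and take $t_0$ from Proposition \ref{prop-good} with $\ell=L$, so that $t_0+1\le8L\trel\log(1/\epsilon)$. We may assume that $t:=\tmix(\epsilon;x)-t_0-1\ge0$. As in \eqref{eq-upper}, there is a connected set $K$ with $\pi(K)>1-\delta$ and $\P_x(\tau_K>t)>\delta$.

Let $\mu=\E_x\tau_K$ and $w=\sqrt{7L\kappa\log(1/\delta)}$, where $\kappa=1/(1-\rho_K)\le\frac43\trel$. The upper tail bound of Theorem \ref{thm-hit} forces $\sqrt t\le\sqrt\mu+w$. The lower tail bound then gives $\P_x(\sqrt{\tau_K}\ge\sqrt t-2w)\ge1-\delta$. By \eqref{eq-lower},
$$\sqrt{\tmix(\epsilon;x)}-\sqrt{\tmix(1-\epsilon;x)}\le2w+\sqrt{t_0+1}\le\big(2\sqrt{56/3}+\sqrt8\big)\sqrt{L\trel\log(1/\epsilon)}~,$$
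and the constant is less than $12$. \qed

\subsection{Continuous-time chains}
Let $Q$ be an irreducible generator, and let $\trel=1/\gamma$, where $\gamma$ is the minimum of $\langle-Qf,f\rangle$ over real mean-zero $f$ of norm $1$. For small $h>0$, the kernel $I+hQ$ is lazy, has the same graph and stationary distribution as $Q$, and is reversible if $Q$ is. Its norm on mean-zero functions is $1-h\gamma+O(h^2)$, so $h$ times its relaxation-time tends to $\trel$.

We also have $(I+hQ)^{\lfloor t/h\rfloor}\to e^{tQ}$. The continuous-time distance $d(t;x)$ is continuous, and it is strictly decreasing while positive, because $e^{tQ}$ has positive entries for $t>0$. Hence $h$ times each mixing-time of $I+hQ$ tends to the corresponding mixing-time of $Q$. Letting $h\to0$ extends Theorems \ref{thm-1} and \ref{thm-all} to continuous time.

\subsection{Proof of Corollary \ref{cor-nonrev}}
Sufficiency of \eqref{eq-product} follows from Theorem \ref{thm-all} by maximizing over $x$. For necessity, assume cutoff, so that $d(2\tmix)\to0$. Let $L$ now denote a common bound on the cycle lengths. In continuous time, we may rescale so that the generator is $P-I$ for a stochastic matrix $P$.

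In both cases, put $A=I-P$. Let $f$ be a real mean-zero function of norm $1$ that minimizes $\cE$, and let $\gamma=\cE(f)$. If $P$ is $\alpha$-lazy, then writing $P=\alpha I+(1-\alpha)P'$ gives $\|Pg\|^2\le\|g\|^2-2\alpha\cE(g)$, so that $\trel\le1/(\alpha\gamma)$. It thus suffices to show that $\gamma\,\tmix\to\infty$. Suppose instead that $\gamma\,\tmix\le C$ along a subsequence, and consider the entire functions
$$F_n(z)=\langle e^{-zA/\gamma}f,f\rangle~.$$

By \eqref{eq-dilation}, $A=J^*(I-V)J$, and each nonzero eigenvalue of $I-V$ has argument at most $\frac\pi2-\frac\pi L$ in absolute value. This has two consequences. First, $\Re\langle zAg,g\rangle\ge0$ whenever $|\arg z|\le\pi/L$, so $|F_n|\le1$ in that sector. Second, by Cauchy--Schwarz in an eigenbasis of $V$, we have $|\langle Ag,f\rangle|\le L\sqrt{\cE(g)\cE(f)}$ for real $g$. Since $\int_0^\infty\cE(e^{-sA}f)\,ds=\frac12$, the latter gives, for $t>0$,
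\begin{equation}\label{eq-small-t}
1-F_n(t)=\int_0^{t/\gamma}\langle Ae^{-sA}f,f\rangle\,ds\le L\sqrt{t/2}~.
\end{equation}

Now fix $t>2C$. The worst-case total-variation distance $d_n^*$ of $e^{-tA/\gamma}$ from $\pi$ tends to $0$. In continuous time this holds because $t/\gamma\ge2\tmix$. In discrete time we use in addition that a Poisson variable of mean $t/\gamma$ exceeds $2\tmix$ with probability tending to $1$, as $\tmix\to\infty$. The operator $g\mapsto e^{-tA/\gamma}g-\E_\pi g$ has norm at most $2d_n^*$ on $L^\infty(\pi)$ and at most $2$ on $L^1(\pi)$. By interpolation, $|F_n(t)|\le2\sqrt{d_n^*}\to0$.

By Montel's theorem, a subsequence of $(F_n)$ converges to an analytic function on the open sector. This limit vanishes on $(2C,\infty)$, and hence identically. That contradicts \eqref{eq-small-t} for small $t$. \qed

\section{Concluding remarks and open problems}\label{sec:conclusion}
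\begin{itemize}
\item A closing remark in \cite{DLP} suggests that the cutoff criterion already fails when a path is closed into a cycle. From a prescribed starting point the window on a cycle can indeed be large, as in Proposition \ref{prop-tight}(b). For reversible chains and the worst starting point, however, Theorem \ref{thm-1} shows that the criterion holds on cycles. The tail in Aldous's example cannot be dispensed with.

\medskip
\item Proposition \ref{prop-worst} holds for all chains. For non-reversible chains, though, we have proved Proposition \ref{prop-good} only with $\ell=L$.
\begin{question}
Does \eqref{eq-main} hold without reversibility, possibly with a larger constant?
\end{question}

\item We have not tried to optimize the constants. The best constant in \eqref{eq-main} lies between $1$ and $41$.
\begin{question}
Under \eqref{eq-product} and for fixed $\Lambda$, what is the largest possible limit of $(\tmix(\epsilon)-\tmix(1-\epsilon))/\sqrt{\trel\tmix}$?
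\end{question}
\end{itemize}

\end{document}
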